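\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Hit}{\mathrm{Hit}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ad}{ad}
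\DeclareMathOperator*{\avg}{avg}

\title[Hitchin Spaces as Limits of Compact Hyperk\"ahler Manifolds]
{Hitchin Moduli Spaces as Limits of Compact Hyperk\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study Yau's Ricci-flat metrics on moduli spaces of one-dimensional sheaves on a K3 surface, in K\"ahler classes where the fibers of the support map collapse. We prove that near the fiber over a multiple curve $nC$ the rescaled metrics converge smoothly, at a polynomial rate, to Hitchin's $L^2$ metric on the moduli space of rank $n$ Higgs bundles on $C$. The algebraic degeneration of Donagi, Ein and Lazarsfeld is therefore a degeneration of hyperk\"ahler metrics, in every rank and genus. In particular, in genus $2\le g\le9$ and $g=11$, every Hitchin metric with coprime rank and degree is a pointed limit of compact hyperk\"ahler manifolds. The proof rests on a general convergence theorem for Lagrangian fibrations which requires no asymptotic model along the singular fibers.
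\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We consider the moduli space $\cM$ of stable Higgs bundles of coprime rank $n$ and degree $e$ on a compact Riemann surface $C$ of genus $g\ge2$. It carries Hitchin's complete hyperk\"ahler metric $\omega_\Hit$, with holomorphic symplectic form $\Omega_\Hit$ \cite{Hit87}. Our aim is to show that this gauge-theoretic metric occurs inside compact hyperk\"ahler geometry, as a rescaled limit of the metrics given by Yau's theorem.

The motivation comes from real dimension four. There the period computations of \cite{FMSW26} and \cite{DFY26} match parabolic Hitchin spaces with ALG gravitational instantons. Much of the importance of ALG spaces lies in the fact that they appear when one magnifies a singular fiber of a collapsing elliptic K3 surface \cite{CVZ20}. Hitchin spaces are the natural candidates for the same role in higher dimensions. The four-dimensional proof does not carry over, since it glues in a model whose end is known precisely. In higher dimensions the singular Hitchin fibers run out to infinity, and reducible and nonreduced spectral curves occur among them.

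Let $S$ be a K3 surface and $C\subset S$ a smooth ample curve of genus $g$. Fix $n\ge1$ and an integer $\chi$ with
\begin{equation}\label{eq:gcd}
 \gcd\bigl(\chi,\,n(2g-2)\bigr)=1 .
\end{equation}
Let $M$ be the moduli space of $\cO(C)$-stable sheaves on $S$ with Mukai vector $(0,nC,\chi)$. It is a projective irreducible holomorphic symplectic manifold of complex dimension $2d$, where $d=n^2(g-1)+1$ \cite{Muk84,Yos01}. Taking supports gives a Lagrangian fibration
\[
 \pi\colon M\longrightarrow|nC|=\P^d .
\]
Let $\Omega_M$ be the symplectic form, $H$ the pullback of the Fubini--Study class, and $\cL$ the ample determinant line bundle described in Section \ref{sec:family}. We write $[\cL]$ for the class of its curvature. By Yau's theorem, the class $H+\eps[\cL]$ contains a unique Ricci-flat K\"ahler form $\omega_\eps$. The fibers of $\pi$ collapse as $\eps\to0$.

Take $e=\chi+n(g-1)$. Condition \eqref{eq:gcd} loses nothing on the Higgs side: every degree coprime to $n$ arises this way after tensoring with a line bundle, which is an isometry. We normalize $\omega_\Hit$, $\Omega_\Hit$ and $\Omega_M$ by constant factors as in Section \ref{sec:family}.

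\begin{mainthm}
There are open sets $U_\eps$ exhausting $\cM$, open embeddings $\Psi_\eps\colon U_\eps\to M$, numbers $t\sim c\sqrt\eps$, and $\kappa>0$ such that
\[
 \eps^{-1}\Psi_\eps^*\omega_\eps=\omega_\Hit+O(\eps^\kappa),\qquad
 t^{-1}\Psi_\eps^*\Omega_M=\Omega_\Hit+O(\eps^\kappa)
\]
in every $C^k$ norm on every compact set. In suitably rescaled coordinates centered at $[nC]$, the maps $\pi\circ\Psi_\eps$ converge to the Hitchin map. For any points $p_\eps\in\pi^{-1}([nC])$, the pointed manifolds $(M,\eps^{-1}\omega_\eps,p_\eps)$ subconverge in the smooth Cheeger--Gromov sense to $(\cM,\omega_\Hit,p)$, with $p$ in the nilpotent cone.
\end{mainthm}

The convergence holds across all singular fibers, including the nilpotent cone. Corollary \ref{cor:genus} deduces that for $2\le g\le9$ and $g=11$ the Hitchin metric of \emph{every} curve is a limit of compact hyperk\"ahler manifolds.

Section \ref{sec:general} proves a general convergence theorem under a compactness hypothesis and a growth hypothesis. We transplant the model metric to a large region of $M$ and write its difference from Yau's metric as $\ddb u$. Initially $u$ is only polynomially bounded, and it is ambiguous up to pluriharmonic functions on the base. We then use four observations.
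\begin{enumerate}
\item For a hyperk\"ahler form $\omega$, the fiber integral of $\omega^{d+1}$ depends only on periods. This fixes the ambiguity in $u$ over the whole base, discriminant included.
\item The hyperk\"ahler condition is quadratic. It yields an energy inequality involving only derivatives along the fibers, which makes $u$ small over any fixed compact family of smooth fibers.
\item The function $u$ is almost subharmonic for the model metric, and the remaining fibers occupy a small fraction of the volume at every large scale. Iterating the mean value inequality makes $u$ small there too. No analysis of individual singular fibers is needed.
\item Bishop's volume inequality for Yau's metric upgrades closeness in $L^1$ to closeness in $C^\infty$.
\end{enumerate}

Section \ref{sec:family} recalls the algebraic degeneration of $M$ to $\cM$ and checks the compactness hypothesis. Section \ref{sec:growth} proves the growth hypothesis. Its main point is that scaling the Higgs field by $R$ distorts the harmonic metric by at most a power of $R$, uniformly in the spectral curve. Section \ref{sec:limits} draws the conclusions.

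\subsection{Relation to Other Work}
The degeneration of $M$ to $\cM$ as an algebraic integrable system is due to Donagi, Ein and Lazarsfeld \cite{DEL97}. Its version for abelian surfaces was used to compare cohomology in \cite{dCMS22}. These works do not concern the metrics.

For elliptic K3 surfaces, the collapsing metrics are described near singular fibers by Gross--Wilson \cite{GW00} and Chen--Viaclovsky--Zhang \cite{CVZ20}. The identification of four-dimensional Hitchin spaces with gravitational instantons is the subject of \cite{FMSW26,DFY26} and of Cao's preprints \cite{Cao26a,Cao26b}. For higher-dimensional hyperk\"ahler manifolds, convergence away from the singular fibers is proved in \cite{GTZ13}, and the Gromov--Hausdorff limit is identified in \cite{TZ20}. Li \cite{Li19} describes the bubbles at nodal fibers of K3-fibered threefolds. For a smooth fiber, which is our case $n=1$, the rescaled limit is flat and was already known. We know of no earlier identification of the limit at a nonreduced fiber of a compact hyperk\"ahler manifold of complex dimension greater than two. The asymptotics of $\omega_\Hit$ over smooth spectral curves \cite{Fre20,Moc23} are not used here.

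Several ingredients are borrowed. The fiber integral in (1) is the metric on a Deligne pairing, and its curvature is the special K\"ahler form of \cite{Fre99}. The use of the spectral gap of the fibers in (2) is in the spirit of Hein's Liouville theorem \cite{Hei19}. Step (4) uses the segment inequality of Cheeger--Colding \cite{CC96} and resembles the volume arguments of \cite{APS24}. Section \ref{sec:growth} uses the convexity and properness of Donaldson's functional \cite{Don85,Sim88}.

\subsection{Compatible Metrics and Standard Estimates}
Let $(X,\Omega)$ be a holomorphic symplectic manifold of complex dimension $2d$. A Hermitian form $\omega$ is \emph{compatible} with $\Omega$ if at each point $\Omega=\sum_j e^{2j-1}\wedge e^{2j}$ in some unitary coframe. A compatible K\"ahler form is hyperk\"ahler. Contraction with $\Omega$ then multiplies lengths by a universal constant. Put
\[
 \Theta=(\Omega\wedge\bar\Omega)^{d-1},\qquad \mu=\omega^2\wedge\Theta .
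\]
The form $\mu$ is a universal multiple of both $(\Omega\wedge\bar\Omega)^d$ and the Riemannian volume form. We write $\Delta_\omega=\tr_\omega\ddb$, and $\avg$ denotes an average.

\smallskip\noindent\textbf{Useful Estimates:}
\begin{itemize}
\item For a compatible $\omega$, a $(1,1)$-form $\alpha$, and $(1,0)$-forms $a,b$,
\begin{equation}\label{eq:pairing}
 \alpha\wedge\omega\wedge\Theta=\tfrac1{2d}(\tr_\omega\alpha)\mu,\qquad
 ia\wedge\bar a\wedge ib\wedge\bar b\wedge\Theta=c\,|\Omega^{-1}(a,b)|^2\mu
\end{equation}
with $c>0$. The first identity follows from $\mathrm{Sp}(d)$-invariance. The second holds because $a\wedge b\wedge\Omega^{d-1}$ is a constant multiple of $\Omega^{-1}(a,b)\Omega^d$.

\item If $\omega,\omega'$ are both compatible, their relative eigenvalues come in pairs $\lambda^{\pm1}$. Hence there is a function $U\ge0$ with
\begin{equation}\label{eq:U}
 \tr_\omega\omega'=\tr_{\omega'}\omega=2d(1+U),\qquad \lambda+\lambda^{-1}-2\le2dU .
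\end{equation}

\item Let $B(r)$ denote concentric balls in a complete Ricci-flat manifold, and let $\Delta$ be the Laplacian of a metric within a factor $2$ of the given one. Moser's estimates hold with constants depending only on the dimension \cite{SC92}. For a constant $k\ge0$ they read
\begin{align}
 \sup_{B(r)}v&\le C\Bigl(\avg_{B(2r)}v_++kr^2\Bigr)&&\text{if $\Delta v\ge-k$ on $B(2r)$},\label{eq:mean}\\
 \avg_{B(r)}v&\le C\Bigl(\inf_{B(r)}v+kr^2\Bigr)&&\text{if $v\ge0$ and $\Delta v\le k$ on $B(4r)$}.\label{eq:harnack}
\end{align}
The case $k>0$ reduces to $k=0$ by taking the product with a line and adding a quadratic function of the new variable.

\item If a Ricci-flat K\"ahler form on a Euclidean ball satisfies $K^{-1}\omega_E\le\omega\le K\omega_E$, then on the half ball
\begin{equation}\label{eq:calabi}
 \|\omega\|_{C^k}\le C_kK^{N_k}.
\end{equation}
Indeed, let $\Gamma$ be the Christoffel symbols. Calabi's identities \cite{PSS07} give $\Delta|\Gamma|^2=|\nabla\Gamma|^2+|\bar\nabla\Gamma|^2$ and $\Delta\tr_{\omega_E}\omega\ge K^{-1}|\Gamma|^2$. For a cutoff $\zeta$, the function $\zeta^2|\Gamma|^2+CK^2\tr_{\omega_E}\omega$ is therefore subharmonic. This proves the case $k=1$. Linear elliptic estimates on balls of radius $K^{-N}$ give the rest.

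\item Let $D'\Subset D\subset\C^d$ be bounded convex domains and $E\in L^1(D)$. There is a pluriharmonic $h$ on $D'$ with
\begin{equation}\label{eq:ph}
 \|E-h\|_{L^1(D')}\le C\cdot\operatorname{mass}_D(\ddb E).
\end{equation}
To see this, subtract the Newton potential of $\Delta E$. What remains is harmonic, so its complex Hessian is bounded in $C^k$ on a smaller domain by a multiple of the mass. Now apply the $\partial\bar\partial$-Poincar\'e lemma.
\end{itemize}

\section{A General Convergence Theorem}\label{sec:general}

\subsection{Homogeneous Families}
Let $\C^\times$ act on $\mathcal B=\C^d$ with positive integer weights $w_j$. Put $|b|=\max_j|b_j|^{1/w_j}$, and write $\|b\|$ for the Euclidean norm.

\begin{definition}
A \emph{homogeneous family} consists of the following data.
\begin{enumerate}
\item A complex manifold $\cX$ and a proper holomorphic surjection $(t,f)\colon\cX\to\C\times\mathcal B$ with connected fibers, such that $t$ is a submersion with fibers $X_t$ of dimension $2d$.
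\item A holomorphic family of symplectic forms $\Omega_t$ on $X_t$ for which $f$ is a Lagrangian fibration.
\item A $\C^\times$-action $\rho_\lambda\colon X_t\to X_{t/\lambda}$ with $f\circ\rho_\lambda=\lambda\cdot f$ and $\rho_\lambda^*\Omega_{t/\lambda}=\lambda\Omega_t$.
\item An equivariant holomorphic line bundle $\cL$ on $\cX$.
\end{enumerate}
We write $T_r=\{|f|\le r\}$ for the \emph{tube} of radius $r$ in any $X_t$.
\end{definition}

\begin{theorem}\label{thm:general}
Let $\cX$ be a homogeneous family, and assume the following.
\begin{itemize}
\item The \emph{compactness hypothesis}: $f\colon X_1\to\mathcal B$ is the restriction to an affine chart of a Lagrangian fibration $\pi\colon M\to\P^d$ of a projective irreducible holomorphic symplectic manifold. The form $\Omega_1$ extends to $M$, and $\cL$ extends as an ample line bundle.
\item The \emph{growth hypothesis}: $X_0$ has a complete compatible K\"ahler form $\omega_0$ which is the curvature of a Hermitian metric on $\cL$. Moreover:
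\begin{enumerate}
\item[(G1)] $|df_j|\le C(1+|f|)^{w_j-1}$, and the generator of $\rho$ has length at most $C(1+|f|)$;
\item[(G2)] for $R\ge2$, on $T_4$ we have $\rho_R^*\omega_0\le R^N\omega_0$ and $\rho_R^*\omega_0=\omega_0+\ddb\psi_R$ with $|\psi_R|\le R^N$.
\end{enumerate}
\end{itemize}
Let $\omega_\eps\in H+\eps[\cL]$ be the Ricci-flat form on $M$. Let $t>0$ be the number for which $\eps^{-1}\omega_\eps$ is compatible with $t^{-1}\Omega_1$, and put $\omega_Y=\eps^{-1}\rho_t^*\omega_\eps$ on $X_t$. Then there is $\kappa>0$ with the following property. For every compact $K\subset X_0$, every smooth family of embeddings $\iota_t$ of a neighborhood of $K$ into $X_t$ with $\iota_0=\mathrm{id}$, and every $k$,
\[
 \|\iota_t^*\omega_Y-\omega_0\|_{C^k(K)}=O(t^\kappa).
\]
\end{theorem}

The number $t$ exists because $\omega_\eps$ has holonomy $\mathrm{Sp}(d)$. Comparing total volumes shows that $t^2/\eps$ has a positive limit. The form $\omega_Y$ is compatible with $\Omega_t$.

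We use two known estimates for $\omega_\eps$. Fix a positive curvature form $\omega_\cL$ of $\cL$ on $M$. Then, uniformly for $0<\eps\le1$,
\begin{equation}\label{eq:yau}
 \omega_\eps=\pi^*\omega_{FS}+\eps\omega_\cL+\ddb\varphi_\eps\ \text{ with }\ |\varphi_\eps|\le C,
 \qquad \pi^*\omega_{FS}\le C\omega_\eps .
\end{equation}
The first is due to \cite{DP10,EGZ08}, and the second is the Schwarz lemma \cite[Lemma 3.1]{Tos10}. On $X_t$ the second gives
\begin{equation}\label{eq:schwarz}
 |d(t^{w_j}f_j)|_{\omega_Y}\le Ct\qquad\text{on }T_{2/t}.
\end{equation}

The rest of this section proves the theorem. We set
\[
 R=t^{-\delta},\qquad\eta=t^{1/2},\qquad\sigma=t^{1/(8d+8)},
\]
where $\delta>0$ is a small fixed number. Exponents called $N$ may change from line to line but never depend on $\delta$. We may therefore choose $\delta$ so that the finitely many factors $R^N$ below are dominated by any prescribed power of $t^{-1}$. Throughout, $t$ is sufficiently small.

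\subsection{An Approximate Solution}
Fix $p\in X_0$, and let $B_0(r)$ be the $\omega_0$-ball of radius $r$ about $p$.

\begin{lemma}\label{lem:balls}
There is $A>1$ such that $T_{r/A}\subset B_0(r)\subset T_{Ar}$ for large $r$. The volume of $B_0(r)$ is comparable to $r^{2d}$.
\end{lemma}
\begin{proof}
By (G1), the function $\max(1,|f|)$ is Lipschitz, which gives the second inclusion. Also by (G1), the $\mathbb R_{>0}$-orbit joining a point of $T_r$ to the compact set $T_1$ has length at most $Cr$. This gives the first inclusion. Finally, $\rho_r^*\mu=r^{2d}\mu$.
\end{proof}

\begin{lemma}\label{lem:approx}
There are an embedding $\Psi$ of $T_{3R}\subset X_0$ into $X_t$, whose image contains $T_{2R}$, and a K\"ahler form $\omega_A$ on the image, with the following properties.
\begin{enumerate}
\item[(a)] The tensors $\Psi^*\omega_A-\omega_0$, $\Psi^*\Omega_t-\Omega_0$ and $f\circ\Psi-f$, together with three covariant derivatives, have $\omega_0$-norm at most $\eta$.
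\item[(b)] On each fixed compact set, $\Psi$ is $O(\eta)$-close in $C^3$ to the inclusion $X_0\subset\cX$.
\item[(c)] $\omega_Y-\omega_A=\ddb\varphi$ with $|\varphi|\le Ct^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The volume form of $\rho_R^*\omega_0$ is $R^{2d}$ times that of $\omega_0$. So (G2) gives a two-sided bound $R^{-N}\omega_0\le\rho_R^*\omega_0\le R^N\omega_0$ on $T_4$. By \eqref{eq:calabi} and Schauder estimates, $\|\psi_R\|_{C^6}\le R^N$ near $T_3$.

Extend the Hermitian metric on $\cL|_{X_0}$ to a smooth metric on $\cL$, with curvature $\omega_{\rm ref}$. Choose a smooth family of embeddings $\jmath_s\colon T_4\to X_s$ for small $s$, with $\jmath_0=\mathrm{id}$. Put $s=tR$, so that $\rho_R$ maps $X_s$ to $X_t$. Define
\[
 \Psi=\rho_R\circ\jmath_s\circ\rho_R^{-1},\qquad
 \rho_R^*\omega_A=\omega_{\rm ref}|_{X_s}+\ddb(\psi_R\circ\jmath_s^{-1}).
\]
After pullback by $\rho_R$, the tensors in (a) are $O(sR^N)$ in the fixed $C^3$ norm on $T_3$. Measuring them with $\rho_R^*\omega_0$ instead costs another power of $R$. Since $tR^N\le\eta$, this proves (a).

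Along orbit segments contained in a fixed compact subset of $\cX$, the derivatives of $\rho_\lambda^{\pm1}$ are bounded by powers of $\lambda$, by Gr\"onwall's inequality. This proves (b).

By \eqref{eq:yau}, on $T_1\subset X_1$ the form $\eps^{-1}\omega_\eps$ is the curvature of a metric on $\cL$ which differs from our fixed one by a factor $e^{O(1/\eps)}$. The orbit segments joining $T_3\subset X_s$ to $X_1$ lie in a fixed compact set. Pullback by $\rho_s$ therefore changes the fixed metric by a factor $e^{O(\log(1/s))}$. Since $\rho_R^*\omega_Y=\eps^{-1}\rho_s^*\omega_\eps$ and $|\psi_R|\le R^N$, we obtain (c).
\end{proof}

From now on we identify $T_{3R}\subset X_0$ with its image under $\Psi$. Lemma \ref{lem:balls} remains true for the tubes of $X_t$ after enlarging $A$.

In an $\omega_A$-unitary coframe we can write $\Omega_t=\sum c_je^{2j-1}\wedge e^{2j}$ with $c_j=1+O(\eta)$. Rescaling the coframe gives a compatible Hermitian form $\omega_A'$, not necessarily closed, within a factor $1+O(\eta)$ of $\omega_A$. Let $U$ be the function \eqref{eq:U} for the pair $\omega_Y,\omega_A'$. Then \eqref{eq:pairing} and \eqref{eq:U} give
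\begin{equation}\label{eq:basic}
 \Delta_{\omega_A}\varphi\ge U-C\eta,\qquad
 (\ddb\varphi)^2\wedge\Theta\le(C\eta-U)\mu .
\end{equation}
For the second inequality, expand $(\omega_Y-\omega_A)^2\wedge\Theta$. The two square terms contribute $(2+O(\eta))\mu$. The cross term is at most $-2(1-C\eta)(1+U)\mu$. In particular, no upper bound on $\omega_Y$ is needed.

\subsection{Normalizing the Potential}
For a smooth fiber $F_b=f^{-1}(b)$ put
\[
 E(b)=\frac{1}{(d+1)\int_{F_b}\omega_A^d}\int_{F_b}\varphi\sum_{k=0}^d\omega_Y^k\wedge\omega_A^{d-k}.
\]
This is the average of $\varphi$ against a probability measure on $F_b$.

\begin{lemma}\label{lem:normal}
There is a pluriharmonic function $h$ on $\{|b|\le R\}$ with $|h|\le Ct^{-2}$ and $\|E-h\|_{L^1(|b|\le R)}\le t^{1/3}$.
\end{lemma}
\begin{proof}
As currents on $\{|b|<2R\}$, we have $\ddb E=c\,f_*(\omega_Y^{d+1}-\omega_A^{d+1})$ for a fixed constant $c$. Pushforwards of smooth forms put no mass on the discriminant, because its preimage has measure zero. So it suffices to estimate this current at regular values.

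Let $v\in T_b\mathcal B$. Contracting $\Omega_t$ with any lift of $v$ gives a holomorphic one-form $\alpha_v$ on $F_b$, independent of the lift. For a Hermitian form $\omega$, let $|v|_\omega$ be the least length of a lift at a given point of $F_b$. Then $f_*\omega^{d+1}(v,\bar v)$ is a universal multiple of $\int_{F_b}|v|_\omega^2\,\omega^d$. If $\omega$ is compatible, $|v|_\omega$ is a universal multiple of the length of $\alpha_v$, because $F_b$ is Lagrangian. Hence
\[
 f_*\omega^{d+1}(v,\bar v)=c'\int_{F_b}i\alpha_v\wedge\bar\alpha_v\wedge\omega^{d-1}.
\]
This holds exactly for $\omega_Y$, and up to a factor $1+O(\eta)$ for $\omega_A$. The right side is the same for both forms, since they are cohomologous. Thus
\[
 -C\eta\,f_*\omega_A^{d+1}\le\ddb E\le C\eta\,f_*\omega_A^{d+1}.
\]
By (G1) and Lemma \ref{lem:balls}, $f_*\omega_A^{d+1}$ has mass at most $R^N$. Rescale the base by $R$ and apply \eqref{eq:ph} on a domain slightly larger than $\{|b|\le1\}$. This gives $\|E-h\|_{L^1}\le\eta R^N\le t^{1/3}$. The bound on $h$ follows from $|E|\le Ct^{-2}$ and the mean value property.
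\end{proof}

Put $u=\varphi-h\circ f$. On $T_R$ we have $\ddb u=\omega_Y-\omega_A$ and $|u|\le Ct^{-2}$. On a smooth fiber,
\begin{equation}\label{eq:uosc}
 |u|\le\osc_{F_b}\varphi+|E(b)-h(b)| .
\end{equation}

\subsection{Estimates on Smooth Fibers}

\begin{lemma}\label{lem:torus}
Let $(F,\omega_F)$ range over a compact family of flat complex tori of dimension $d$. Suppose that $\phi$ has mean zero and $-C\omega_F\le\ddb\phi\le\Lambda\omega_F$ with $\Lambda\ge2$. Then $\|\Delta\phi\|_{L^1}+\|\phi\|_{L^1}\le C$. If $\|\phi\|_{L^1}\le\tau\le C$, then
\[
 \sup|\phi|\le C\tau^{1/(d+1)}\log(C\Lambda/\tau).
\]
\end{lemma}
\begin{proof}
The function $\Delta\phi$ has mean zero and lies between $-C$ and $C\Lambda$. Green's formula gives the first assertion, and also $|\nabla\phi|\le C\Lambda$.

Fix $x\in F$ and put $\ell=c\,\tau^{1/(2d+2)}$ with $c$ small. On $B(x,2\ell)$ the function $v=\phi+C|z-x|^2$ is plurisubharmonic, and $\avg|v|\le C\ell^2$. So $v\le C\ell^2$ on $B(x,\ell)$. The uniform exponential integrability of plurisubharmonic functions \cite[\S4.4]{Hor90} gives
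\[
 \avg_{B(x,\ell)}\exp(-v/C\ell^2)\le C .
\]
By the gradient bound, $v\le v(x)+C\ell^2$ on $B(x,\ell^2/\Lambda)$. Restricting the integral to this ball gives $-v(x)\le C\ell^2\log(C\Lambda/\ell)$.
\end{proof}

Let $\mathcal B^\circ$ be the set of regular values of $f$ on $X_0$.

\begin{proposition}\label{prop:smooth}
Let $G\subset\mathcal B^\circ\cap\{|b|<1\}$ be compact. For $R^{1/2}\le r\le R$,
\[
 \int_{f^{-1}(r\cdot G)}|u|\,\mu\le C_G\,\sigma r^{2d}.
\]
\end{proposition}
\begin{proof}
Pull everything back by $\rho_r$ to $X_s$, where now $s=tr$. There $\omega_Y$ and $\omega_A'$ are compatible with $r\Omega_s$. Fix an integer $k>1+1/\delta$ and compact sets
\[
 G=G_0\Subset G_1\Subset\dots\Subset G_k\subset\mathcal B^\circ\cap\{|b|<1\}.
\]
Since $s$ is small, the fibers over $G_k$ are smooth. Let $V_j$ be the $\Omega_s$-Hamiltonian vector field of $f_j$. These fields are translation invariant on each fiber, and declaring them orthonormal gives a compact family of flat tori. The measure $\mu_s$ defined by $\Omega_s$ is the product of Haar probability measure on the fibers with a measure on $G_k$ uniformly equivalent to Lebesgue measure. Constants below may depend on $G_k$.

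\emph{Step 1: a Poincar\'e inequality on each fiber.} Let $a_j=|V_j|^2_{\omega_Y}$ and $b_j=|V_j|^2_{\omega_A}$, normalized so that $V_j\bar V_j\varphi=a_j-b_j$. The length of $V_j$ is comparable to $r|df_j|$. Thus (G1) and Lemma \ref{lem:approx} give $b_j\le C$, and \eqref{eq:schwarz} gives $a_j\le t^{-N}$.

On a fiber $F=F_b$, let $\phi=\varphi-\avg_F\varphi$, and put
\[
 L=\log(1/t),\qquad D(b)=\avg_F\sum_j|V_j\phi|^2 .
\]
Lemma \ref{lem:torus} gives $|\phi|\le CL$. Integrating by parts then gives $D\le CL$.

By \eqref{eq:U} applied to the vector $V_j$, together with $b_j\le C$, we have $|a_j-b_j|\le C\sqrt{Ua_j}+C\eta$. Therefore
\[
 D=-\avg_F\phi\sum_j(a_j-b_j)\le C\Bigl(\avg_F\phi^2\sum_ja_j\Bigr)^{1/2}\Bigl(\avg_FU\Bigr)^{1/2}+C\eta D^{1/2}.
\]
Another integration by parts and the flat Poincar\'e inequality give
\[
 \avg_F\phi^2\sum_ja_j=\avg_F\phi^2\sum_jb_j-2\avg_F\phi\sum_j|V_j\phi|^2\le CLD .
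\]
We conclude that
\begin{equation}\label{eq:poincare}
 D(b)\le CL\Bigl(\avg_{F_b}U+\eta^2\Bigr).
\end{equation}

\emph{Step 2: the energy inequality.} Let $\zeta$ be a cutoff on the base which equals $1$ on $G_i$ and is supported in $G_{i+1}$. The form $\Theta$ is closed, and $(\ddb\varphi)^2=-\ddb(i\partial\varphi\wedge\bar\partial\varphi)$. Multiply the second inequality in \eqref{eq:basic} by $\zeta$ and integrate by parts. In terms of the forms $\mu_s,\Theta_s$ defined by $\Omega_s$, the result is
\[
 \int\zeta U\mu_s\le C\eta+r^{-2}\int\ddb\zeta\wedge i\partial\varphi\wedge\bar\partial\varphi\wedge\Theta_s .
\]
We have $\ddb\zeta\le C\sum_ji\,df_j\wedge d\bar f_j$. By \eqref{eq:pairing}, the last integrand is at most $C\sum_j|V_j\varphi|^2\mu_s$. Combining this with \eqref{eq:poincare},
\[
 \int_{G_i}D\le CL\Bigl(\eta+r^{-2}\int_{G_{i+1}}D\Bigr).
\]
Since $r^{-2}\le t^\delta$ and $D\le CL$, iterating $k$ times gives $\int_GD\le t^{1/3}$.

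\emph{Step 3: conclusion.} Apply Lemma \ref{lem:torus} with $\tau=\min\{C,C(D+t)^{1/2}\}$. It gives $\osc_{F_b}\varphi\le CL(D+t)^{1/(2d+2)}$. By H\"older's inequality, $\int_G\osc_{F_b}\varphi\le CLt^{1/(6d+6)}\le\sigma$. Now use \eqref{eq:uosc}, Lemma \ref{lem:normal}, and $\rho_r^*\mu=r^{2d}\mu_s$.
\end{proof}

\subsection{Crossing the Singular Fibers}

\begin{proposition}\label{prop:L1}
For every compact $K\subset X_0$, we have $\sup_Ku\le C\sigma$ and $\int_K(|u|+U)\mu\le C\sigma^{1/2}$.
\end{proposition}
\begin{proof}
Let $\gamma>0$. The singular fibers of $X_0$ have measure zero. So there is a compact $G\subset\mathcal B^\circ\cap\{|b|<1\}$ such that $T_1\smallsetminus f^{-1}(G)$ has $\mu_s$-measure less than $\gamma$ in $X_s$ for all small $s$. By scaling, $T_r\smallsetminus f^{-1}(r\cdot G)\subset X_t$ has measure at most $\gamma r^{2d}$ for $r\le R$.

Put $m(r)=\sup_{B_0(r)}u_+$. By \eqref{eq:basic}, $\Delta_{\omega_A}u\ge-C\eta$. For $R^{1/2}\le r\le R/2A$, apply \eqref{eq:mean} on $B_0(2r)\subset T_{2Ar}$. Split the integral into the part over $2Ar\cdot G$ and the rest. Lemma \ref{lem:balls} and Proposition \ref{prop:smooth} give
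\[
 m(r)\le C_0\gamma\,m(2r)+C_G\sigma ,
\]
where $C_0$ does not depend on $\gamma$.

There are at least $\frac\delta4\log_2(1/t)$ dyadic scales between $R^{2/3}$ and $R/2A$, and $m\le Ct^{-2}$ at the largest one. Fix $\gamma$ so small that $C_0\gamma\le2^{-12/\delta}$. Iteration then gives
\[
 m(R^{2/3})\le Ct^{3}t^{-2}+2C_G\sigma\le C\sigma .
\]

Next put $r_1=AR^{1/2}$. The function $v=m(R^{2/3})-u$ is nonnegative on $B_0(4r_1)$, and $\Delta_{\omega_A}v\le C\eta$. Proposition \ref{prop:smooth} provides a point of $T_{R^{1/2}}\subset B_0(r_1)$ at which $v\le C\sigma$. By \eqref{eq:harnack},
\[
 \int_{B_0(r_1)}|u|\,\mu\le C\sigma R^d\le\sigma^{1/2}.
\]
Finally, multiply $\Delta_{\omega_A}u\ge U-C\eta$ by a fixed cutoff equal to $1$ on $K$, and integrate by parts. This bounds $\int_KU$.
\end{proof}

\subsection{From Integral to Pointwise Estimates}
So far a set of small measure could still be badly distorted by $\omega_Y$. We exclude this using the completeness of Yau's metric. Put $\nu=4d$, and let $K_a=\{\|f\|\le a\}\subset X_t$, which is connected. Let $B_Y$ denote balls in $(M,\eps^{-1}\omega_\eps)$.

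Fix $a>0$. By \eqref{eq:U}, tangent vectors satisfy $|w|_{\omega_Y}\le(1+\xi)|w|_{\omega_0}$ with $\xi=C(\sqrt U+\eta)$. By Proposition \ref{prop:L1}, there is $\kappa_1>0$, independent of $a$, such that $\ell=t^{\kappa_1}$ satisfies
\begin{equation}\label{eq:small}
 \eta+\int_{K_{a+2}}(\xi+U+|u|)\,\mu\le\ell^{\nu+3}.
\end{equation}
The volume forms of $\omega_Y$ and $\omega_0$ agree up to a factor $1+O(\eta)$.

\begin{lemma}\label{lem:noncollapse}
For every $y\in K_a$, the ball $B_Y(y,\ell/4)$ lies in $K_{a+1}$ and has volume at least $c\ell^\nu$.
\end{lemma}
\begin{proof}
Let $[x,z]$ denote the $\omega_0$-geodesic from $x$ to a nearby point $z$. Call $x\in K_{a+1}$ \emph{typical} if
\[
 \int_{B_0(x,\ell)}\Bigl(\int_{[x,z]}\xi\Bigr)dz\le\ell^{\nu+3}.
\]
By the segment inequality \cite{CC96} and \eqref{eq:small}, the integral of the left side over $x\in K_{a+1}$ is at most $C\ell^{2\nu+4}$. So the atypical points have volume at most $C\ell^{\nu+1}$.

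Let $x$ be typical. Outside a set of volume $\ell^{\nu+1}$, every point of $B_0(x,\ell)$ lies in $B_Y(x,\ell+\ell^2)$. This accounts for a volume of at least $(1-C\ell)v_\nu\ell^\nu$, where $v_\nu$ is the volume of the Euclidean unit ball. By Bishop's inequality, the whole of $B_Y(x,\ell+\ell^2)$ has volume at most $(1+C\ell)v_\nu\ell^\nu$. Hence $B_Y(x,\ell)\smallsetminus B_0(x,\ell)$ has volume at most $C\ell^{\nu+1}$. By Bishop--Gromov, all balls of radius at least $\ell/16$ with center in $B_Y(x,\ell)$ have volume at least $c\ell^\nu$.

By \eqref{eq:schwarz}, the ball $B_Y(x,\ell)$ lies in $T_{2/t}\subset X_t$. Consider on it the plurisubharmonic function
\[
 v=\bigl(\log(1+\|f-f(x)\|^2)-\ell\bigr)_+ .
\]
It is at most $C\log(1/t)$, and it vanishes on $B_0(x,\ell)$. By \eqref{eq:mean} we get $v\le C\ell\log(1/t)$ on $B_Y(x,\ell/2)$. Thus the oscillation of $f$ on $B_Y(x,\ell/2)$ tends to zero with $t$.

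Let $Z$ be the set of points of $K_a$ at $\omega_Y$-distance at most $\ell/8$ from the typical set. It is closed and nonempty. If $y\in Z$, then $B_Y(y,\ell/4)\subset B_Y(x,\ell/2)$ for some typical $x$. So both conclusions of the lemma hold at $y$. Moreover, $B_Y(y,\ell/16)$ lies in $K_{a+1}$ and has larger volume than the atypical set, so it contains a typical point. Therefore $Z$ is open in $K_a$, and $Z=K_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Lemma \ref{lem:approx}, the curvature of $\omega_A$ on $K_{a+1}$ is bounded independently of $t$. Since $\omega_Y$ is Ricci-flat, the Chern--Lu inequality gives
\[
 \Delta_{\omega_Y}\log\tr_{\omega_Y}\omega_A\ge-C_1\tr_{\omega_Y}\omega_A .
\]
Also $\Delta_{\omega_Y}u=2d-\tr_{\omega_Y}\omega_A$. So the function $Q=\log\tr_{\omega_Y}\omega_A-C_1u$ satisfies $\Delta_{\omega_Y}Q\ge-2dC_1$. By \eqref{eq:U}, we have $Q_+\le C(1+U+|u|)$.

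For $y\in K_a$, Lemma \ref{lem:noncollapse} and \eqref{eq:small} bound the average of $Q_+$ over $B_Y(y,\ell/4)$. Hence $Q(y)\le C$ by \eqref{eq:mean}. Since $u\le C\sigma$, we get $\omega_A\le C\omega_Y$ on $K_a$. The volume forms are comparable, so the two metrics are uniformly equivalent.

By \eqref{eq:calabi}, applied in holomorphic charts of the submersion $t$, the forms $\omega_Y$ are bounded in every $C^k$ on compact sets. By \eqref{eq:U} and Proposition \ref{prop:L1}, $\omega_Y-\omega_A$ is $O(\sigma^{1/4})$ in $L^1$ there. Parts (a) and (b) of Lemma \ref{lem:approx} now show that $\iota_t^*\omega_Y-\omega_0$ is $O(\sigma^{1/4})$ in $L^1$. Interpolation gives the bound $O(\sigma^{1/5})$ in every $C^k$.
\end{proof}

\section{The Algebraic Moduli Family}\label{sec:family}

We return to the curve $C\subset S$ and recall the degeneration of \cite{DEL97}; see also \cite[\S4]{dCMS22}. Let $z\in H^0(S,\cO(C))$ define $C$, and let $v$ be the tautological section on the total space of $\cO(C)$. The deformation to the normal cone is
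\[
 \mathcal S=\{z=tv\}\subset\operatorname{Tot}\cO(C)\times\C .
\]
Its fiber over $t\ne0$ is $S$, and its fiber over $0$ is $\operatorname{Tot}\cO(C)|_C=T^*C$. The group $\C^\times$ acts by $(v,t)\mapsto(\lambda v,t/\lambda)$. The symplectic form of $S$, divided by $t$, extends over $t=0$ as the canonical form of $T^*C$.

Let $\mathcal B=\bigoplus_{j=1}^nH^0(C,K_C^j)$, with weight $j$ on the $j$th summand. Since $H^1(S,\cO((j-1)C))=0$ for $j\ge1$, we can choose linear lifts $b_j\mapsto\tilde b_j\in H^0(S,\cO(jC))$. Consider the curves
\[
 v^n+\tilde b_1v^{n-1}+\dots+\tilde b_n=0
\]
in the fibers of $\mathcal S$. For $t=0$ these are the spectral curves. For $t\ne0$ they form an affine chart of $|nC|$ centered at $[nC]$.

Let $\cX$ be the relative moduli space of $\cO(C)$-stable sheaves with Euler characteristic $\chi$ whose Fitting support is one of these curves. It is an open subset of Simpson's relative moduli space \cite{Sim94} for the blowup of $S\times\C$ along $C\times\{0\}$. By \eqref{eq:gcd}, semistable sheaves are stable, so the support map $(t,f)\colon\cX\to\C\times\mathcal B$ is proper. The spectral correspondence identifies $f\colon X_0\to\mathcal B$ with the Hitchin fibration of $\cM$.

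Put $P(k)=\chi+kn(2g-2)$. For $l\gg m\gg0$, consider the virtual bundle
\[
 W=P(l)[\cO(mC)]-P(m)[\cO(lC)].
\]
It has positive rank, and $\chi(F\otimes W)=0$ for each of our sheaves $F$. Hence $\cL=\det R\Gamma(F\otimes W)^{-1}$ defines an equivariant line bundle on $\cX$. The same formula defines $\cL$ on $M$, where it is the ample line bundle of Simpson's construction \cite{Sim94}.

\begin{proposition}\label{prop:family}
The family $\cX$ is homogeneous and satisfies the compactness hypothesis. A constant multiple of Hitchin's K\"ahler form is the curvature of a Hermitian metric on $\cL|_{X_0}$.
\end{proposition}
\begin{proof}
Over $t\neq0$, the family is a product by the $\C^\times$-action. The fiber $X_0$ is smooth and irreducible of dimension $2d$. Line bundles on smooth spectral curves deform to $t\ne0$, so $X_0$ lies in the closure of $\cX\smallsetminus X_0$. Along $X_0$, the space $\cX$ therefore has dimension $2d+1$, while its tangent spaces have dimension at most $2d+1$. So $\cX$ is smooth and $t$ is a submersion.

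Mukai's pairing \cite{Muk84} on the fibers of $\mathcal S$ gives the forms $\Omega_t$, with the required weight. For $t=0$ it is a multiple of Hitchin's form, and $f$ is Lagrangian for every $t$ \cite{DEL97}. The fibers are connected because the general one is. The compactness hypothesis holds by construction.

On $X_0$ we have $\cL=\det R\Gamma(C,E\otimes W|_C)^{-1}$. On the affine space of pairs $(\bar\partial_E,\Phi)$, Quillen's metric \cite{Qui85} multiplied by a suitable factor $\exp(-c\|\Phi\|^2)$ has curvature a positive multiple of the flat K\"ahler form. Since $\chi(E\otimes W|_C)=0$, this Hermitian line bundle descends to the K\"ahler quotient. There its curvature is the same multiple of the $L^2$ form; see \cite{BS06}.
\end{proof}

We scale $\omega_\Hit=\omega_0$ to equal this curvature. We then scale the family $\Omega_t$ so that $\Omega_\Hit=\Omega_0$ is compatible with it, and let $\Omega_M$ be the extension of $\Omega_1$.

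\section{Growth of the Hitchin Metric}\label{sec:growth}

Fix a conformal metric on $C$. For a stable Higgs bundle $(E,\Phi)$, let $h_R$ be the harmonic metric of $(E,R\Phi)$. We normalize these metrics to have a common determinant, so that $h_R=h_1e^{s_R}$ with $s_R$ self-adjoint and trace-free.

\begin{proposition}\label{prop:distortion}
For $(E,\Phi)$ in a compact subset of $\cM$ and $R\ge2$, we have $\sup_C|s_R|\le C\log R$.
\end{proposition}
\begin{proof}
Let $\vartheta(x)=(e^x-1-x)/x^2$. Norms without a subscript refer to $h_1$. For trace-free self-adjoint $s$, Donaldson's functional for $(E,R\Phi)$ is
\[
 \cD_R(s)=\int_Ci\tr(sF_{h_1})+\int_C\langle\vartheta(\ad s)\bar\partial s,\bar\partial s\rangle
 +R^2\bigl(\|\Phi\|^2_{h_1e^s}-\|\Phi\|^2\bigr).
\]
It is convex along geodesics of metrics and is minimized at $s_R$ \cite{Don85,Sim88}. Since $h_1$ is harmonic,
\begin{equation}\label{eq:D1}
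 \cD_1(s)=\int_C\langle\vartheta(\ad s)D''s,D''s\rangle,\qquad D''=\bar\partial+\ad\Phi .
\end{equation}
These integrals are conformally invariant. On a branched cover $\tau\colon C'\to C$, the metric $\tau^*h_R$ still solves the trace-free Hitchin equation. It therefore minimizes the functional among \emph{all} metrics on $\tau^*E$ with the given determinant. We exploit this by choosing a test metric on a cover.

\emph{Step 1: an invariant flag of bounded degree.} Let $C'$ be the smooth curve given by the splitting field of the characteristic polynomial. Then $\deg\tau\le n!$. The branch points of $\tau$ are zeros of the discriminant of the reduced spectral curve, so the genus of $C'$ is bounded. The eigenvalues $\lambda_1,\dots,\lambda_n$ of $\Phi$ are sections of $\tau^*K_C$. By the Chern--Weil formula, subsheaves of $\tau^*E$ have degree bounded above.

We construct $\Phi$-invariant subbundles $E_k$ of rank $k$ with $\deg E_k\ge-C$, starting from $E_0=0$. Given $E_k$, the quotient $Q=\tau^*E/E_k$ has bounded degree, and its subsheaves have degree bounded above. Let $\lambda$ be an eigenvalue of $\Phi$ on $Q$. The image of $\Phi-\lambda\colon Q\to Q\otimes\tau^*K_C$ has degree bounded above, so the kernel has degree bounded below. By Riemann--Roch, the kernel contains a line subbundle of degree bounded below. Its preimage is $E_{k+1}$.

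\emph{Step 2: the test metric.} Let $\Pi_k$ be the orthogonal projection onto $E_k$, and put
\[
 s=-2\log R\sum_{k=1}^{n-1}\Bigl(\Pi_k-\frac kn\Bigr).
\]
In the orthogonal splitting of the flag, write $\bar\partial_E$ as a diagonal operator plus a strictly upper triangular form $\beta$. Chern--Weil and Step 1 give $\|\beta\|^2\le\sum_k\|\bar\partial\Pi_k\|^2\le C$.

On strictly upper triangular entries, the eigenvalues $x$ of $\ad s$ lie in $[-2n\log R,-2\log R]$. For such $x$ we have $x^2\vartheta(x)\le|x|$. So the first two terms of $\cD_R(s)$ are at most $C\log R$. The squared norm of the strictly upper triangular part of $\Phi$ is multiplied by at most $R^{-2}$.

Put $I=\int_C\sum_k|\lambda_k|^2$. Dividing by $\deg\tau$, minimality gives
\[
 \cD_R(s_R)\le C\log R+R^2(I-\|\Phi\|^2)+\|\Phi\|^2 .
\]
On the other hand, $\|\Phi\|^2_{h}\ge I$ for every metric $h$, by Schur's inequality. Hence
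\begin{equation}\label{eq:Dlog}
 \cD_1(s_R)=\cD_R(s_R)-(R^2-1)\bigl(\|\Phi\|^2_{h_R}-\|\Phi\|^2\bigr)\le C\log R+I\le C\log R .
\end{equation}

\emph{Step 3: the supremum.} Write $s=s_R$. Since $\vartheta(x)\ge c/(1+|x|)$, formula \eqref{eq:D1} and Cauchy--Schwarz give
\[
 \|D''s\|_{L^1}^2\le C\cD_1(s)(1+\|s\|_{L^1}).
\]
For trace-free self-adjoint $s$ we also have $\|s\|_{L^1}\le C\|D''s\|_{L^1}$, uniformly on our compact set. This follows from Rellich compactness, because $|\nabla s|$ is a multiple of $|\bar\partial s|$ and stable Higgs bundles are simple. Thus $\|s\|_{L^1}\le C\log R$.

Let $v=\log\tr e^s$. Its derivative involves only the component of $\bar\partial s$ commuting with $s$, on which $\vartheta=\frac12$. So \eqref{eq:D1} and \eqref{eq:Dlog} give $\|\nabla v\|_{L^2}^2\le C\log R$. Moreover, $\Delta v\ge-CR^2$ by \cite[Lemma 3.1]{Sim88}, applied to the Higgs field $R\Phi$. Therefore, for any $x\in C$,
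\[
 v(x)\le C+\avg_{B(x,1/R)}v\le C+C\|v\|_{L^1}+C\sqrt{\log R}\,\|\nabla v\|_{L^2}\le C\log R .
\]
The middle inequality is the standard bound for the change of averages between concentric disks in dimension two. Since $s$ is trace-free, this bounds $|s|$.
\end{proof}

\begin{corollary}\label{cor:growth}
Hitchin's metric satisfies the growth hypothesis.
\end{corollary}
\begin{proof}
The metric is complete because the rank and degree are coprime \cite{Hit87}. It is a curvature form by Proposition \ref{prop:family}.

Hitchin's equation gives $\Delta\log|\Phi|^2\ge c\,|[\Phi,\Phi^*]|^2/|\Phi|^2-C$. Pointwise linear algebra gives $|[\Phi,\Phi^*]|\ge c(|\Phi|^2-\sum|\lambda_k|^2)$. The maximum principle then yields Simpson's estimate $\sup_C|\Phi|\le C(1+|f|)$; compare \cite[Lemma 2.7]{Sim92}.

The length of a tangent vector is the least $L^2$ norm of a representative $(\dot A,\dot\Phi)$. The generator of $\rho$ is represented by $(0,\Phi)$. The variation of the $j$th characteristic coefficient is pointwise at most $C|\Phi|^{j-1}|\dot\Phi|$, and it lies in a fixed finite-dimensional space. This proves (G1).

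The differential of $\rho_R$ sends the class of $(\dot A,\dot\Phi)$ to that of $(\dot A,R\dot\Phi)$. By Proposition \ref{prop:distortion}, on $T_4$ the $h_R$-norm of the latter is at most $R^N$ times the $h_1$-norm of the former. So $\rho_R^*\omega_0\le R^N\omega_0$ after enlarging $N$. Finally, a multiple of $\|\Phi\|_{L^2}^2$ is the moment map of the circle action \cite{Hit87}. Hence $\rho_R^*\omega_0=\omega_0+\ddb\psi_R$ with
\[
 \psi_R=c\int_1^R\rho_r^*\|\Phi\|^2_{L^2}\,\frac{dr}r ,
\]
and $|\psi_R|\le CR^2$ on $T_4$. This proves (G2).
\end{proof}

\section{Hitchin Spaces as Limits}\label{sec:limits}

\begin{theorem}\label{thm:main}
There are open sets $U_\eps$ exhausting $\cM$, open embeddings $\Psi_\eps\colon U_\eps\to M$, numbers $t\sim c\sqrt\eps$, and $\kappa>0$ such that
\[
 \eps^{-1}\Psi_\eps^*\omega_\eps=\omega_\Hit+O(\eps^\kappa),\qquad
 t^{-1}\Psi_\eps^*\Omega_M=\Omega_\Hit+O(\eps^\kappa)
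\]
in every $C^k$ norm on every compact set. In suitably rescaled coordinates centered at $[nC]$, the maps $\pi\circ\Psi_\eps$ converge to the Hitchin map. For any points $p_\eps\in\pi^{-1}([nC])$, the pointed manifolds $(M,\eps^{-1}\omega_\eps,p_\eps)$ subconverge in the smooth Cheeger--Gromov sense to $(\cM,\omega_\Hit,p)$, with $p$ in the nilpotent cone.
\end{theorem}
\begin{proof}
Theorem \ref{thm:general} applies by Proposition \ref{prop:family} and Corollary \ref{cor:growth}. Lift $\partial/\partial\operatorname{Re}t$ to a smooth vector field on $\cX$. Let $\iota_t$ be its flow from $X_0$, defined on open sets which exhaust $X_0$ as $t\to0$. Put $\Psi_\eps=\rho_t\circ\iota_t$.

The first estimate is Theorem \ref{thm:general}. The second holds because $t^{-1}\Psi_\eps^*\Omega_M=\iota_t^*\Omega_t$. In the coordinates $t^{-j}b_j$, the map $\pi\circ\Psi_\eps$ is $f\circ\iota_t$, which converges to $f$.

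The points $\rho_t^{-1}(p_\eps)\in X_t$ lie over $b=0$. By properness they subconverge to a point $p$ of the nilpotent cone. Since $\omega_\Hit$ is complete, each $\eps^{-1}\omega_\eps$-ball of fixed radius about $p_\eps$ eventually lies in the image of a fixed compact set. This gives pointed convergence.
\end{proof}

\begin{corollary}\label{cor:genus}
Let $C$ be any compact Riemann surface of genus $2\le g\le9$ or $g=11$, and let $n,e$ be coprime. Then $(\cM,\omega_\Hit)$ is a pointed smooth limit of compact irreducible hyperk\"ahler manifolds.
\end{corollary}
\begin{proof}
In these genera a general curve is an ample divisor on a K3 surface \cite{MM83,Muk88}, and Theorem \ref{thm:main} applies to it. On compact sets, harmonic metrics and harmonic representatives depend smoothly on the complex structure of $C$, by the implicit function theorem. Hence so does $\omega_\Hit$. Approximate $C$ by general curves and pass to a diagonal sequence.
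\end{proof}

\begin{remark}
For $n\ge2$ the manifold $\cM$ contains rational curves, so its metric is not flat. Theorem \ref{thm:main} then shows that the curvature of $\omega_\eps$ near the fiber over $[nC]$ is at least of order $\eps^{-1}$. The diameter of that fiber in $M$ is comparable to $\sqrt\eps$.
\end{remark}

\begin{remark}
We have not treated non-coprime degrees, where both moduli spaces are singular, or the parabolic spaces of \cite{DFY26}. Theorem \ref{thm:general} does not mention Higgs bundles. For strongly parabolic spaces it reduces the analogous statement to constructing the algebraic family and proving the growth hypothesis in the presence of weights.
\end{remark}

\end{document}
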